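\documentclass[11pt,a4paper]{article}
\usepackage[UKenglish]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathcal C}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{rem*}{Remark}

\title{\bf The exact Khintchine criterion for increasing denominators, and the threshold for GCD sums of rough numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which rates of approximation are available along every increasing sequence of denominators. For non-increasing $\psi$, the inequality $\lVert a_n\alpha\rVert\le\psi(n)$ has infinitely many solutions for every strictly increasing integer sequence $(a_n)_n$ and almost every $\alpha$ if and only if
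\[
\sum_n \psi(n)\,\frac{(\log\log n)^{1/4}\exp(2\sqrt{\log\log n})}{\log n}=\infty.
\]
We also find the order of magnitude of the largest normalized GCD sum of $N$ integers without prime factors up to $T$, for large $T$. It is bounded exactly when $\log T\ge 8\log N/(\log\log N+O(1))^2$. This solves a problem of Hauke-Treuer and Munsch.
\end{abstract}

\section{Introduction and statement of results}

\subsection{Khintchine's theorem along subsequences}

Let $\psi:\N\to[0,1/2)$ be non-increasing, and let $\lVert\cdot\rVert$ denote the distance to the nearest integer. By Khintchine's theorem, $\lVert n\alpha\rVert\le\psi(n)$ has infinitely many solutions for almost every $\alpha$ precisely when $\sum_n\psi(n)$ diverges. Given a sequence $\A=(a_n)_n$ of distinct positive integers, one can ask the same question about
\[
W(\psi,\A):=\{\alpha\in[0,1):\lVert a_n\alpha\rVert\le\psi(n)\text{ for infinitely many }n\}.
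\]
The same fraction may now be written with many of the denominators $a_n$, and divergence of $\sum_n\psi(n)$ is no longer enough \cite{DS,CHPR}. The problem is to find the condition on $\psi$ that gives full measure whatever the sequence.

Hauke-Treuer and Munsch \cite{HM}, building on work of Aistleitner, El-Baz and Munsch \cite{AEM}, showed that $\psi(n)=1/n$ works for all sequences of distinct integers, while no $\psi(n)=o(1/n)$ does. For \emph{increasing} sequences they proved that the condition
\begin{equation}\label{HMcond}
\sum_n\psi(n)\frac{\log\log n}{\log n}=\infty
\end{equation}
suffices, which allows $\psi(n)=1/(n(\log\log n)^2)$. Almost a full factor $\log n$ separates \eqref{HMcond} from Khintchine's condition, and they left open whether $1/(n(\log n)^\varepsilon)$ is admissible.

\subsection{Asymptotic approximation}

Our main result settles the problem for increasing sequences. Put
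\[
F(x):=\frac{(\log\log x)^{1/4}\exp\bigl(2\sqrt{\log\log x}\bigr)}{\log x}\qquad(x\ge100),
\]
and $F(x):=F(100)$ for $1\le x\le100$. This function is non-increasing.

\begin{thm}\label{main}
Let $\psi:\N\to[0,1/2)$ be non-increasing.
\begin{itemize}
\item[(i)] If $\sum_n\psi(n)F(n)=\infty$, then $W(\psi,\A)$ has full measure for every strictly increasing sequence $\A$ of positive integers.
\item[(ii)] If $\sum_n\psi(n)F(n)<\infty$, then $W(\psi,\A)$ is a null set for some such sequence.
\end{itemize}
\end{thm}

In particular, $1/(n(\log n)^\varepsilon)$ is not admissible for any $\varepsilon>0$. The following special case is immediate.

\begin{cor}\label{rate}
For every strictly increasing sequence of positive integers and almost every $\alpha$,
\[
\liminf_{n\to\infty}\ n\,(\log\log n)^{5/4}\exp\bigl(2\sqrt{\log\log n}\bigr)\,\lVert a_n\alpha\rVert=0.
\]
This becomes false if $5/4$ is replaced by any larger number.
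\end{cor}

\subsection{The proportion of new fractions}

The function $F$ comes from a finite extremal problem. For $A=\{a_1<\dots<a_N\}\subset\N$, let $\varphi_A(n)$ count the fractions $j/a_n$, $1\le j\le a_n$, that cannot be written with a denominator $a_m$, $m<n$. Sorting fractions by their reduced denominator gives
\begin{equation}\label{Phi}
\Phi(A):=\sum_{n\le N}\frac{\varphi_A(n)}{a_n}=\sum_{d\ge1}\varphi(d)\max_{a\in A,\ d\mid a}\frac1a,
\end{equation}
where an empty maximum is $0$. The average $\Phi(A)/N$ was introduced by Cassels \cite{Cassels}, who proved Khintchine's theorem along sequences for which it stays bounded away from zero. We determine how small it can be.

\begin{thm}\label{fractions}
For all $N\ge1$ we have
\[
\inf_{A\subset\N,\ |A|=N}\frac{\Phi(A)}N\asymp F(N).
\]
\end{thm}

\begin{rem*}
Let $B$ be any set of $N$ integers in $[1,X]$, with least common multiple $Q$. Applied to $\{Q/b:b\in B\}$, Theorem \ref{fractions} shows that the integers with a divisor in $B$ have density $\gg F(N)N/X$. For the interval $B=(N,2N]$, Ford \cite{Ford} proved that this density is $\asymp(\log N)^{-0.086\ldots}(\log\log N)^{-3/2}$. The sets behind the upper bound in Theorem \ref{fractions} are therefore very different from intervals.
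\end{rem*}

\subsection{GCD sums of rough numbers}

Call a positive integer $T$-rough if all its prime factors exceed $T$, and put
\[
\Gamma(N,T):=\sup_{\M}\frac1{|\M|}\sum_{m,n\in\M}\frac{\gcd(m,n)}{\sqrt{mn}},
\]
where $\M$ runs over the non-empty sets of at most $N$ integers that are $T$-rough.\footnote{Requiring $|\M|=N$, as in \cite{HM}, changes the supremum by a factor of at most $2$: take $\lfloor N/|\M|\rfloor$ disjoint dilates of $\M$ and add further elements. Allowing the prime factor $T$ itself does not affect our statements either.}
Without the roughness condition, such sums go back to G\'al \cite{Gal}. After work of Aistleitner, Berkes and Seip \cite{ABS} and of Bondarenko and Seip \cite{BS}, an asymptotic formula for $\log\Gamma(N,1)$ was found by de la Bret\`eche and Tenenbaum \cite{BT}.

Hauke-Treuer and Munsch \cite{HM} showed that $\Gamma(N,T)$ is bounded for $\log T=20\log N/\log\log N$ and unbounded for $\log T=(\log N)^{1-\varepsilon}$. They posed the problem of finding the sharp condition on $T$. It can be read off from the next theorem.

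\begin{thm}\label{gcd}
Uniformly for large $N$ and $\exp((\log N)^{3/4})\le T\le N$,
\[
\Gamma(N,T)\asymp1+\frac1{\log N}\exp\left(\sqrt{\frac{8\log N}{\log T}}\right).
\]
\end{thm}

Since $\Gamma(N,T)$ is non-increasing in $T$, we obtain the following answer.

\begin{cor}\label{threshold}
Let $T:\N\to(1,\infty)$. Then $\limsup_{N\to\infty}\Gamma(N,T(N))<\infty$ if and only if there is a constant $C$ such that, for all large $N$,
\[
\log T(N)\ge\frac{8\log N}{(\log\log N+C)^2}.
\]
\end{cor}

\begin{rem*}
Inserted into the argument of \cite{HM}, Corollary \ref{threshold} only replaces $\log\log n$ by $(\log\log n)^2$ in \eqref{HMcond}. Theorem \ref{main} needs a different selection of fractions. We do not treat the uniform problem or the minimal gaps studied in \cite{HM}.
\end{rem*}

\subsection*{Organization of the paper}

Section \ref{sec:ideas} explains the ideas and their origins. Section \ref{sec:gcd} contains the estimates for GCD sums and the proof of Theorem \ref{gcd}. Theorems \ref{main} and \ref{fractions} are proved in Section \ref{sec:approx}. The letter $p$ always denotes a prime, and all implied constants are absolute.

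\section{Heuristics and the general strategy}\label{sec:ideas}

This section is informal and is not used in the proofs.

\subsection{Ideas for asymptotic approximation}

As in \cite{HM}, we use Catlin's conjecture, proved by Koukoulopoulos and Maynard \cite{KM}, to reduce the problem to counting distinct fractions $j/a$. Here $a$ runs over $N$ integers of comparable size. In \cite{AEM,HM}, one keeps the fractions whose numerator shares no prime $p\le T$ with the denominator. They make up a proportion $\gg1/\log T$, and for large $T$ they rarely coincide.

We instead allow the numerator some small prime factors, subject to a budget. Write $L=\log\log N$ and $\log P=(\log N)/\sqrt L$, and give a prime $p\le P$ the cost
\[
y_p=\log\log P-\log\log p.
\]
In a set of $N$ integers, a typical element has at most about $e^{y_p}$ prime factors on the logarithmic scale of $p$ that can be exchanged freely for others. So a factor $p$ in the numerator should multiply the number of competing representations by about $e^{y_p}$. Only a proportion of about $1/\log N$ of these have a denominator of the right size. A fraction should therefore be new if the costs of the primes in its numerator add up to at most about $L$. These costs behave like a Poisson process of intensity $1$, so such numerators have density about
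\[
\frac1{\log P}\sum_{k\ge0}\frac{L^k}{k!^2}\asymp F(N).
\]
Changing the budget by $O(\sqrt L)$ changes this by a bounded factor. We can thus afford to lose $\exp(O(\sqrt L))$ when counting coincidences, and still obtain the exact order.

For the matching construction we take denominators $Q/b$, as Duffin and Schaeffer \cite{DS} did. The integers $b$ form a level set of a multiplicative weight, which spreads their prime factors over about $\sqrt L$ logarithmic scales.

\subsection{Ideas for GCD sums}

We first compress the set, following G\'al \cite{Gal} and Bondarenko and Seip \cite{BS}; this was adapted to rough numbers in \cite{HM}. Exponents are compressed towards $0$ from both sides, so that each prime becomes two letters. This doubling produces the constant $\sqrt8=2\sqrt2$, as it does in \cite{BT}.

In \cite{HM}, a factor $1/\log T$ is saved by ordering each pair by size and applying a sieve. We order pairs by a multiplicative height that is matched to the weights of a Schur test. This keeps the logarithmic saving and also gives the optimal exponential factor.

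\section{Proofs for GCD sums}\label{sec:gcd}

\subsection{Prerequisites}

Throughout this section $N$ is large, and the parameters satisfy
\begin{equation}\label{range}
(\log N)^{3/4}\le\log T\le\log N,\qquad\frac1{\log N}\le\lambda\le\frac2{\log T},\qquad0\le\tau\le2.
\end{equation}
Let $w$ be completely multiplicative with $w(p)=\min\{1,(\lambda\log p)^\tau\}$, and put
\[
Z:=\exp\Bigl(2\sum_{p>T}\frac{w(p)}{p(p^\lambda-1)}\Bigr),\qquad r(m,n):=\frac{mn}{\gcd(m,n)^2}.
\]
Part (a) of the next proposition gives the upper bound in Theorem \ref{gcd}. Part (b) is the input for Theorem \ref{main}.

\begin{prop}\label{key}
Let $\M$ be a set of at most $N$ integers that are $T$-rough.
\begin{itemize}
\item[(a)] If $\tau=0$, then $\displaystyle\sum_{m,n\in\M}r(m,n)^{-1/2}\ll|\M|\,(1+\lambda N^\lambda Z)$.
\item[(b)] If $\tau\ge1$, then $\displaystyle\sum_{m,n\in\M}\sqrt{\frac{w(r(m,n))}{r(m,n)}}\,\log r(m,n)\ll|\M|\,N^\lambda Z$.
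\end{itemize}
\end{prop}

Set $\nu=0$ in case (a) and $\nu=1$ in case (b). Define $K(1)=1$, and $K(r)=\sqrt{w(r)/r}\,(\log r)^\nu$ for $T$-rough $r>1$. Since $T$ is large and $\sqrt{w(p)/p}\,\log p$ decreases for $p>T$, we have
\begin{equation}\label{mono}
K(rt)\le t^{-1/3}K(r),\qquad K(rp')\le K(rp)
\end{equation}
for all $T$-rough $r,t$ and all primes $p'\ge p>T$.

Let $q_1\le q_2\le\cdots$ list every prime $p>T$ twice. We call the indices \emph{letters}, and identify the two letters belonging to $p$ with $(p,+)$ and $(p,-)$. A function of letters is extended to finite sets of letters by taking products; for example, $q(X)=\prod_{i\in X}q_i$. A family $\C$ of finite sets of letters is \emph{complete} if it is closed under taking subsets, and under replacing a letter of a set by a smaller letter not in that set.

\begin{lem}\label{compress}
For non-empty $\M$ as in Proposition \ref{key}, there is a complete family $\C$ with $1\le|\C|\le N$ and
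\[
\frac1{|\M|}\sum_{m,n\in\M}K(r(m,n))\le\frac2{|\C|}\sum_{X,Y\in\C}K(q(X\triangle Y)).
\]
\end{lem}

\begin{proof}
Identify the elements of $\M$ with their exponent vectors $x=(x_p)_p$, indexed by the finitely many primes that occur. Then $r(x,y)=\prod_pp^{|x_p-y_p|}$, and this makes sense for negative entries too.

Fix $p$, and replace every fibre of $\M$ in direction $p$ by the initial segment of $0,1,-1,2,-2,\dots$ of the same size. By the rearrangement inequality \cite[Theorem 371]{HLP}, for non-increasing $k\ge0$ these initial segments maximize $\sum_{u\in S,\,v\in S'}k(|u-v|)$ among sets $S,S'\subset\Z$ of given sizes. So the sum does not decrease. Repeating this for all $p$ until nothing changes, we may assume that $\M$ is closed under setting a coordinate to $0$. Every $x\in\M$ then has at most $\log N/\log2$ non-zero coordinates.

Associate to $x$ the set of letters $X=\{(p,\operatorname{sgn}x_p):x_p\ne0\}$, and let $c_X$ be the number of $x\in\M$ associated to $X$. If $x,y$ are associated to $X,Y$, then $r(x,y)=q(X\triangle Y)\,t$ for some $T$-rough integer $t$. Fix $x$ and $Y$. For a prime $p$ occurring in $Y$, at most one value of $y_p$ makes the exponent of $p$ in $t$ zero, and at most two values give any other exponent. Hence, by \eqref{mono}, the sum of $K(r(x,y))$ over the $y$ associated to $Y$ is at most
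\[
(1+3T^{-1/3})^{2\log N}K(q(X\triangle Y))\le2K(q(X\triangle Y)).
\]
By symmetry, the whole sum is at most
\[
2\sum_{X,Y}\min\{c_X,c_Y\}K(q(X\triangle Y))=2\sum_{l\ge1}\ \sum_{X,Y\in\C_l}K(q(X\triangle Y)),\qquad\C_l:=\{X:c_X\ge l\}.
\]
As $\sum_l|\C_l|=|\M|$, some non-empty $\C_l$ satisfies the required inequality. It remains to make this family complete without changing its size or decreasing its sum.

First, for a letter $i$, delete $i$ from every member $X$ for which $X\setminus\{i\}$ is not a member. By \eqref{mono} this does not decrease the sum. If no such operation changes the family, it is closed under subsets.

Next, suppose that the family is closed under subsets, and let $i<j$. Group its members by their part outside $\{i,j\}$. In shorthand, the non-empty fibres can only be
\[
\{\emptyset\},\quad\{\emptyset,i\},\quad\{\emptyset,j\},\quad\{\emptyset,i,j\},\quad\{\emptyset,i,j,ij\}.
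\]
Replace every fibre $\{\emptyset,j\}$ by $\{\emptyset,i\}$. Between two given fibres the kernel takes values $k_\emptyset\ge k_i\ge k_j\ge k_{ij}$, according to the symmetric difference inside $\{i,j\}$. The interaction of a changed fibre with a fibre of each of the five types increases by
\[
k_i-k_j,\quad k_\emptyset-k_j+k_i-k_{ij},\quad2(k_i-k_j),\quad0,\quad0,
\]
respectively. So the sum again does not decrease.

Whenever one of these two operations changes the family, it lowers $\sum_X\sum_{i\in X}i$. After finitely many steps the family is therefore complete.
\end{proof}

Call a letter $i$ \emph{small} if $i\le T(\log N)^{-20}$, and \emph{large} otherwise.

\begin{lem}\label{height}
Let $\C$ be complete with $|\C|\le N$. Let $X\in\C$, and let $X'$ be its set of large letters. Then
\[
|X|\le2\log N,\qquad\log q(X)\ll(\log N)^2,\qquad q(X')^\lambda\le2N^\lambda.
\]
\end{lem}

\begin{proof}
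Completeness gives $2^{|X|}\le N$ and $i\le N$ for $i\in X$. By Chebyshev's bound, $q_i\ll(T+i)\log N$ for $i\le N$. This proves the first two claims, and shows that $q_i\le i(\log N)^{22}$ for $i\in X'$.

Write $X'=\{i_1<\dots<i_k\}$. Every set of distinct letters $j_1,\dots,j_k$ with $j_l\le i_l$ lies in $\C$. Hence
\[
N\ge\frac1{k!}\prod_{l\le k}(i_l-l+1)\ge q(X')(\log N)^{-24k}.
\]
As $q(X')\ge T^k$, this gives $k\le2(\log N)^{1/4}$. Then $\lambda k\log\log N=o(1)$, and the last claim follows.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

Let $\C$ be the family from Lemma \ref{compress}. Define
\[
\rho_i:=\begin{cases}q_i^\lambda-1&\text{if $i$ is large},\\(\log N)^{-10}&\text{if $i$ is small},\end{cases}
\qquad\sigma_i:=\frac{w(q_i)}{q_i\rho_i},\qquad H_i:=\frac{\rho_i}{\sigma_i}.
\]
The diagonal contributes $|\C|$. By symmetry, it suffices to fix $X\in\C$ and prove
\begin{equation}\label{row}
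\sum_{\substack{Y\in\C,\ Y\ne X\\H(Y)\le H(X)}}K(q(X\triangle Y))\ll\lambda^{1-\nu}N^\lambda Z.
\end{equation}
Put $V=X\setminus Y$ and $U=Y\setminus X$. Let $E(t)=e^{-t/2}$ for $t\ge0$, and $E(t)=0$ for $t<0$. Since $\sqrt{w(q_i)/q_i}=\rho_iH_i^{-1/2}=\sigma_iH_i^{1/2}$, the summand in \eqref{row} equals
\[
\rho(V)\,\sigma(U)\,E\bigl(\log H(V)-\log H(U)\bigr)\,\bigl(\log q(U\cup V)\bigr)^\nu.
\]
For sets consisting of large letters, Lemma \ref{height} and the definition of $Z$ give
\[
\sum_{V\subseteq X'}\rho(V)=q(X')^\lambda\le2N^\lambda,\qquad\sum_U\sigma(U)\le Z.
\]
The small letters of $X$ have $\sum\rho_i\ll(\log N)^{-9}$, and all small letters together have $\sum\sigma_i\le(\log N)^{-10}$. Moreover $\log q(U\cup V)\ll(\log N)^2$. So the terms of \eqref{row} in which $U\cup V$ contains a small letter contribute $\ll(\log N)^{-7}N^\lambda Z$, which is acceptable.

From now on all letters are large. It remains to show, for fixed $V$ and $z=\log H(V)$, that
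\begin{equation}\label{inner}
\sum_{U:\ U\cup V\ne\emptyset}\sigma(U)\,E(z-\log H(U))\,\bigl(\log q(U\cup V)\bigr)^\nu\ll\lambda^{1-\nu}Z.
\end{equation}
We have $H_i/q_i=(q_i^\lambda-1)^2/w(q_i)$. By \eqref{range}, this implies $q_i^{1/2}\le H_i\le q_i^2$. Also, $H_i/q_i$ is a non-decreasing function of $q_i$, because $(x^\lambda-1)/\log x$ increases and $\tau\le2$. Thus, if $\log H_i$ is confined to a unit interval, so is $\log q_i$. By Chebyshev's bound,
\begin{equation}\label{local}
\sum_i\frac{\log q_i}{q_i}\,E(t-\log H_i)\ll1\qquad\text{uniformly for }t\in\mathbb R.
\end{equation}

\underline{Case (a).} If $U=\emptyset$, then $V\ne\emptyset$, and the term is at most $T^{-1/4}\le\lambda$. Otherwise let $i$ be the largest letter of $U$, and suppose that $y<\log q_i\le2y$, where $y=2^l\log T$ with $l\ge0$. The possible sets $U\setminus\{i\}$ have total $\sigma$-weight at most
\[
Z\exp\Bigl(-2\sum_{\log p>2y}\frac1{p(p^\lambda-1)}\Bigr)\ll Ze^{-c/(\lambda y)}
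\]
for an absolute $c>0$. For $\lambda y\le1$ this follows from the primes with $2y<\log p\le4y$, and for $\lambda y>1$ it is trivial. Also $\sigma_i\le(\lambda y^2)^{-1}(\log q_i)/q_i$. We fix $U\setminus\{i\}$ and sum over $i$ by \eqref{local}. This bounds the contribution to \eqref{inner} by
\[
\ll\lambda Z\sum_y(\lambda y)^{-2}e^{-c/(\lambda y)}\ll\lambda Z.
\]

\underline{Case (b).} With $D=z-\log H(U)\ge0$, we have
\[
\log q(U\cup V)\le2\log H(U)+2\log H(V)\le2D+8\sum_{i\in U}\log q_i.
\]
As $DE(D)\ll1$, the first term contributes $O(Z)$ to \eqref{inner}. For the second, note that $\tau\ge1$ gives $w(p)\le\lambda\log p$, and so $\sigma_i\le1/q_i$. We fix $U\setminus\{i\}$ and sum over $i$ by \eqref{local}, which again gives $O(Z)$. \qed

\subsection{Proof of Theorem \ref{gcd}}

Take $\tau=0$ and
\[
s:=\sqrt{\frac{\log N}{2\log T}},\qquad\lambda:=\frac1{s\log T},\qquad\text{so that}\quad N^\lambda=e^{2s}.
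\]
Then \eqref{range} holds. In what follows, sums over primes are evaluated by partial summation from Mertens' theorem, in the variable $t=\lambda\log p$. The resulting errors are $O(s^2/\log T)=o(1)$. In particular,
\[
\log Z=2\int_{1/s}^\infty\frac{dt}{t(e^t-1)}+O(1)=2s-\log s+O(1),
\]
and therefore
\begin{equation}\label{value}
\lambda N^\lambda Z\asymp\frac{e^{4s}}{s^2\log T}\asymp\frac1{\log N}\exp\left(\sqrt{\frac{8\log N}{\log T}}\right).
\end{equation}
The upper bound follows from Proposition \ref{key}(a). Since $\Gamma(N,T)\ge1$, it remains to prove $\Gamma(N,T)\gg\lambda N^\lambda Z$ when $s$ is large.

We use only the letters with $q_i\le N$. For all of them, small or large, we now put
\[
\rho_i=q_i^\lambda-1,\qquad\sigma_i=\frac1{q_i\rho_i},\qquad H_i=q_i\rho_i^2,
\]
and we write $\ell(X)=\lambda\log q(X)$. Call $X$ \emph{admissible} if it contains no prime with both signs. To such an $X$ we attach the $T$-rough integer $\prod_{T<p\le N}p\cdot\prod_{(p,\pm)\in X}p^{\pm1}$. The integers $m,n$ attached to $X,Y$ satisfy $r(m,n)=q(X\triangle Y)$.

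Let $\mathbf D,\mathbf U,\mathbf X$ be random sets of letters with laws
\[
\PP(\mathbf D=D)=\frac1{Z_0H(D)},\qquad\PP(\mathbf U=U)=\frac{\sigma(U)}{Z_1},\qquad\PP(\mathbf X=X)=\frac{q(X)^\lambda}{Z_2H(X)},
\]
where $Z_0,Z_1,Z_2$ are normalizing constants. In each of these sets the letters occur independently, with probabilities $O(s^2/q_i)$. Each set is therefore admissible with probability $1-O(s^4/T)$. We have $Z_1\asymp Z$. Since $q_i^\lambda/H_i=1/H_i+\sigma_i$, we also have $Z_2\le Z_0Z_1$. Further,
\begin{align*}
\E\,\ell(\mathbf D)+\E\,\ell(\mathbf U)&=2\int_{1/s}^{2s}\frac{e^t\,dt}{(e^t-1)^2}+O(1)=2s+O(1),\\
\operatorname{Var}\ell(\mathbf U)&=2\int_{1/s}^{2s}\frac{t\,dt}{e^t-1}+O(1)=O(1),\\
\operatorname{Var}\ell(\mathbf D)&=2\int_{1/s}^{2s}\frac{t\,dt}{(e^t-1)^2}+O(1)=2\log s+O(1),
\end{align*}
and likewise $\operatorname{Var}\ell(\mathbf X)=2\log s+O(1)$. For both $\ell(\mathbf D)$ and $\ell(\mathbf X)$, the third absolute central moments of the summands add up to $\ll1+\int_0^\infty t^2e^t(e^t-1)^{-2}\,dt\ll1$. By the Berry--Esseen theorem, their distribution functions differ from the corresponding Gaussian ones by $O((\log s)^{-3/2})$.

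Since $\log H_i\asymp\log q_i$, the variance of $\lambda\log H(\mathbf U)$ is also $O(1)$. Let $\mathcal U$ consist of the admissible $U$ for which $\ell(U)$ and $\lambda\log H(U)$ are both within $C$ of their means. For a large absolute constant $C$, Chebyshev's inequality gives $\PP(\mathbf U\in\mathcal U)\ge3/4$. Define
\begin{align*}
\mathcal D&:=\{D\text{ admissible}:2s-C-2\le\ell(D)+\E\,\ell(\mathbf U)\le2s-C-1\},\\
\mathcal X&:=\{X\text{ admissible}:2s-2C-2\le\ell(X)\le2s-1\}.
\end{align*}
The Gaussian approximation yields
\begin{equation}\label{masses}
\sum_{D\in\mathcal D}\frac1{H(D)}\gg\frac{Z_0}{\sqrt{\log s}},\qquad\sum_{X\in\mathcal X}\frac1{H(X)}\ll\frac{N^{-\lambda}Z_0Z}{\sqrt{\log s}}.
\end{equation}

Every $X\in\mathcal X$ has $q(X)\le N/T$, and each integer $n$ equals $q(X)$ for at most $2^{\omega(n)}$ admissible sets. Hence $|\mathcal X|\le N$. Applying the definition of $\Gamma$ to the level sets of $1/H$ on $\mathcal X$ and integrating, we obtain
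\begin{equation}\label{layer}
S:=\sum_{X,Y\in\mathcal X}\frac{\min\{1/H(X),1/H(Y)\}}{\sqrt{q(X\triangle Y)}}\le\Gamma(N,T)\sum_{X\in\mathcal X}\frac1{H(X)}.
\end{equation}

To bound $S$ from below, note that for $X,Y\in\mathcal X$,
\[
\sum_{D\subseteq X\cap Y}\frac1{\sqrt{q(X\setminus D)q(Y\setminus D)}}=\frac1{\sqrt{q(X\triangle Y)}}\prod_{i\in X\cap Y}\Bigl(1+\frac1{q_i}\Bigr)\le\frac2{\sqrt{q(X\triangle Y)}}.
\]
For $D\in\mathcal D$, let $\mathcal U_D$ consist of those $U\in\mathcal U$ that involve no prime occurring in $D$. Then $\PP(\mathbf U\in\mathcal U_D)\ge1/2$, and $D\cup U\in\mathcal X$ for $U\in\mathcal U_D$. Consequently
\[
2S\ge\sum_{D\in\mathcal D}\frac1{H(D)}\sum_{U,U'\in\mathcal U_D}\frac{\min\{1/H(U),1/H(U')\}}{\sqrt{q(U)q(U')}}.
\]
Split $\mathcal U_D$ into $O(1/\lambda)$ classes according to $\lfloor\log H(U)\rfloor$. As $\sigma_i=(q_iH_i)^{-1/2}$, a pair from the same class contributes $\gg\sigma(U)\sigma(U')$. By Cauchy--Schwarz, the inner sum is $\gg\lambda Z^2$. Together with \eqref{masses} and \eqref{layer}, this gives $\Gamma(N,T)\gg\lambda N^\lambda Z$. By \eqref{value}, the proof is complete. \qed

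\section{Proofs of the results on asymptotic approximation}\label{sec:approx}

\subsection{Prerequisites}

For finite $A\subset\N$, let $R(A):=\{j/a:a\in A,\ 1\le j\le a\}$. Its size is the sum of $\varphi(d)$ over all $d$ dividing an element of $A$. For non-negative weights $(\xi_a)_{a\in A}$ we therefore have
\begin{equation}\label{cake}
\sum_d\varphi(d)\max_{a\in A,\ d\mid a}\xi_a=\int_0^\infty\bigl|R(\{a\in A:\xi_a>t\})\bigr|\,dt.
\end{equation}
Clearly $|R(cA)|=c\,|R(A)|$ for $c\in\N$, and so $\Phi(cA)=\Phi(A)$. By \eqref{Phi}, $\Phi$ is monotone and subadditive. If $A$ and $A'$ are composed of disjoint sets of primes, their product set satisfies $\Phi(AA')=\Phi(A)\Phi(A')$.

In the next two subsections we write
\[
L:=\log\log N,\qquad\beta:=L^{-1/2}.
\]
Given a parameter $P$, we put $y_p:=\log\log P-\log\log p$ and $y(g):=\sum_{p\mid g}y_p$.

\subsection{Every set of denominators gives many fractions}

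\begin{prop}\label{many}
Let $A\subset[X,2X)$ be a set of at most $N$ positive integers. Then $|R(A)|\gg F(N)X|A|$.
\end{prop}

For bounded $N$ this follows from $|R(A)|\ge\max A$, so let $N$ be large. We use the notation of Section \ref{sec:gcd} with
\[
\log T=(\log N)^{3/4},\qquad\log P=\beta\log N,\qquad\lambda=\frac1{\log P},\qquad\tau=1+\beta.
\]
Thus $w(p)=e^{-(1+\beta)y_p}$ for $p\le P$, and $w(p)=1$ for $p>P$. We have $N^\lambda=e^{\sqrt L}$ and
\[
\log Z\le2\sum_{T<p\le P}\frac{(\lambda\log p)^\beta}p+2\sum_{p>P}\frac1{\lambda p\log p}\le\frac2\beta+O(1).
\]
Hence
\begin{equation}\label{loss}
N^\lambda Z\ll e^{3\sqrt L}.
\end{equation}
Let $\G$ be the set of squarefree $g$, composed of primes in $(T,P]$, such that
\begin{equation}\label{budget}
w(u)\log u\ge e^{3\sqrt L}\qquad\text{for every divisor $u>1$ of $g$}.
\end{equation}
This set is closed under taking divisors.

\begin{lem}\label{Gmass}
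We have $\sum_{g\in\G}1/g\gg L^{-1/4}e^{2\sqrt L}$.
\end{lem}

\begin{proof}
Let $Y=L-6\sqrt L$, and let $k$ be an integer with $|k-\sqrt L|\le L^{1/4}$. Call a point of the simplex $\{x\in[0,\infty)^k:x_1+\dots+x_k\le Y\}$ \emph{regular} if
\[
\max_ix_i\le L^{2/3},\qquad\sum_{i:\ x_i\le\sqrt L}x_i\ge L^{3/4},\qquad\min_{i\ne l}|x_i-x_l|>L^{-2}.
\]
A uniformly random point of the simplex has coordinates $Y\zeta_i/(\zeta_0+\dots+\zeta_k)$, where the $\zeta_i$ are independent exponential variables of mean $1$. With probability $1-o(1)$ the following hold:
\begin{itemize}
\item the factor $Y/(\zeta_0+\dots+\zeta_k)$ lies in $[\frac12\sqrt L,2\sqrt L]$;
\item all $\zeta_i$ are at most $2\log k$, and any two differ by at least $k^{-3}$;
\item at least $k/10$ of $\zeta_1,\dots,\zeta_k$ lie in $[\frac14,\frac12]$.
\end{itemize}
These imply regularity, so the regular points have volume $(1-o(1))Y^k/k!$.

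Divide $[0,\infty)$ into half-open intervals of length $L^{-2}$. By Mertens' theorem, each such interval $J$ that meets $[0,L^{2/3}]$ satisfies $\sum_{y_p\in J}1/p=L^{-2}+O(1/\log T)$, and the primes counted lie in $(T,P]$. Consider the products $g=p_1\cdots p_k$ for which $(y_{p_1},\dots,y_{p_k})$ lies in the same grid box as a regular point. They are squarefree, and their reciprocals add up to at least $(1-o(1))Y^k/k!^2$.

We check that these $g$ lie in $\G$. Note that $y(g)\le Y+1$. Let $u>1$ divide $g$, and let $p$ be its largest prime factor. We claim that
\[
y_p+y(u)\le Y+\sqrt L+2.
\]
This is clear if $y_p\le\sqrt L+1$. Otherwise $u$ omits all primes $p'\mid g$ with $y_{p'}\le\sqrt L+1$. Their values $y_{p'}$ add up to at least $L^{3/4}-1\ge y_p$, and the claim follows again. Since $\beta y(u)\le\sqrt L$, we obtain
\[
\log\bigl(w(u)\log u\bigr)\ge\log\log P-y_p-(1+\beta)y(u)\ge4\sqrt L-\tfrac12\log L-2\ge3\sqrt L,
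\]
which is \eqref{budget}.

Finally, Stirling's formula gives $Y^k/k!^2\asymp L^{-1/2}e^{2\sqrt L}$ for each of the $\asymp L^{1/4}$ values of $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{many}]
After dilating $A$ and $X$, we may assume that $Q=\prod_{p\le P}p^2$ divides every $a\in A$. Call $j\in\N$ \emph{good} if its $P$-smooth part lies in $\G$. Divisors of good numbers are good. The good numbers form a union of residue classes modulo $Q$. By Lemma \ref{Gmass}, their density is
\[
\kappa=\prod_{p\le P}\Bigl(1-\frac1p\Bigr)\sum_{g\in\G}\frac1g\gg\frac{\sqrt L}{\log N}\,L^{-1/4}e^{2\sqrt L}=F(N).
\]
Put $R_a:=\{j/a:1\le j\le a,\ j\text{ good}\}$, so that $|R_a|=\kappa a$.

Let $a\ne a'$ be in $A$, and write $a=uc$, $a'=vc$ with $c=\gcd(a,a')$. An element of $R_a\cap R_{a'}$ has the form $j/c$ with $uj$ and $vj$ good. Hence
\[
|R_a\cap R_{a'}|\le\kappa c\le\frac{2\kappa X}{\sqrt{uv}},
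\]
and the intersection is empty unless $u$ and $v$ are good.

Suppose that they are good. Then they are $T$-rough, so $a$ and $a'$ have the same $T$-smooth part. Also $u,v>1$, because $u\ne v$ and $1/2<u/v<2$. Every good $u>1$ satisfies $w(u)\log u\ge e^{3\sqrt L}$. Indeed, this follows from \eqref{budget} if $u$ has a prime factor up to $P$, and otherwise $w(u)=1$ and $u>P$. As $uv=r(a,a')$, we conclude that
\[
|R_a\cap R_{a'}|\le2\kappa Xe^{-3\sqrt L}\sqrt{\frac{w(r(a,a'))}{r(a,a')}}\,\log r(a,a').
\]
We group the elements of $A$ by their $T$-smooth part, and apply Proposition \ref{key}(b) to the $T$-rough parts in each group. With \eqref{loss} and the diagonal terms, this gives $\sum_{a,a'\in A}|R_a\cap R_{a'}|\ll\kappa X|A|$. By Cauchy--Schwarz,
\[
|R(A)|\ge\frac{(\sum_a|R_a|)^2}{\sum_{a,a'}|R_a\cap R_{a'}|}\gg\kappa X|A|\gg F(N)X|A|.\qedhere
\]
\end{proof}

\subsection{Denominators with few new fractions}

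\begin{prop}\label{few}
For every $N\ge1$ there is a set $A$ of $N$ positive integers with $\Phi(A)\ll NF(N)$.
\end{prop}

\begin{proof}
We may assume that $N$ is large. It suffices to find a non-empty $A$ with $|A|\le N$ and $\Phi(A)\ll F(N)|A|$. We can then take $\lceil N/|A|\rceil$ disjoint dilates and delete the surplus elements. We construct $A$ as a product set $A'A''$, treating small and large primes separately.

\medskip
\underline{Small primes.} Let $h=\lfloor\sqrt{\log N}\rfloor$, and let $A'$ be the set of divisors of $\prod_{p\le h}p^h$. Then $|A'|=(h+1)^{\pi(h)}\le\sqrt N$, and
\begin{equation}\label{smallpart}
\Phi(A')=\sum_{d\in A'}\frac{\varphi(d)}d=|A'|\prod_{p\le h}\Bigl(1-\frac h{(h+1)p}\Bigr)\ll\frac{|A'|}L.
\end{equation}

\underline{Large primes.} We now take
\[
T=(\log N)^2,\qquad\log P=\tfrac18\beta\log N,\qquad Q=\prod_{T<p\le P}p.
\]
For $b\mid Q$ put $\theta(b):=e^{(1-\beta)y(b)}$, and let $\Theta:=\sum_{b\mid Q}\theta(b)/b$. Under the probability measure proportional to $\theta(b)/b$, the mean of $\log b$ is at most
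\[
\sum_{p\mid Q}\frac{\theta(p)\log p}p=\log P\sum_{p\mid Q}\frac{e^{-\beta y_p}}p\le\frac{2\log P}\beta=\frac{\log N}4.
\]
For $t>0$ define
\[
B_t:=\{b\mid Q:\ b\le\sqrt N,\ \theta(b)/b>t\},\qquad A_t:=\{Q/b:b\in B_t\}.
\]
By Markov's inequality,
\begin{equation}\label{sizes}
\int_0^\infty|A_t|\,dt=\sum_{b\mid Q,\ b\le\sqrt N}\frac{\theta(b)}b\ge\frac\Theta2.
\end{equation}

Substituting $d=Q/x$ in \eqref{Phi} gives
\[
\Phi(A_t)=\frac{\varphi(Q)}Q\sum_{x\mid Q}\frac1{\varphi(x)}\max\{b\in B_t:b\mid x\}.
\]
Fix $x$, and split its divisors $b\le\sqrt N$ into at most $\log N$ dyadic ranges. A range contributes at most $2\max\theta(b)$ to $\int_0^\infty\max\{b\in B_t:b\mid x\}\,dt$, with the maximum taken over that range. Write $x=bg$. If $\theta(g)>\log N$, then $\theta(b)<\theta(x)/\log N$. Therefore
\[
\int_0^\infty\max\{b\in B_t:b\mid x\}\,dt\le2\theta(x)+2\sum_{\substack{bg=x\\\theta(g)\le\log N}}\theta(b).
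\]
Since $\theta(p)\le\log N$ and $p>T$ for $p\mid Q$, we have $\sum_{b\mid Q}\theta(b)/\varphi(b)\ll\Theta$. Also $\varphi(Q)/Q\ll L^{3/2}/\log N$. With $Y:=L/(1-\beta)=L+O(\sqrt L)$, it follows that
\begin{equation}\label{Phis}
\int_0^\infty\Phi(A_t)\,dt\ll\frac{\Theta L^{3/2}}{\log N}\sum_{g\mid Q,\ y(g)\le Y}\frac1{\varphi(g)}.
\end{equation}

By Mertens' theorem there is an absolute constant $C$ such that $\sum_{p\mid Q,\ y_p\le v}1/(p-1)\le v+C/L$ for all $v\ge0$. So every non-increasing $f:\mathbb R\to[0,\infty)$ satisfies
\[
\sum_{p\mid Q}\frac{f(y_p)}{p-1}\le\int_{-C/L}^\infty f(v)\,dv.
\]
Applying this to each prime factor of $g$ in turn, we bound the sum in \eqref{Phis} by
\[
\sum_{k\ge0}\frac{(Y+Ck/L)^k}{k!^2}\le\sum_{k\le L}\frac{(Y+C)^k}{k!^2}+\sum_{k>L}\frac{(3k)^k}{k!^2}\ll L^{-1/4}e^{2\sqrt L}.
\]
The last step uses $\max_kz^k/k!\ll z^{-1/2}e^z$ with $z=\sqrt{Y+C}$.

Comparing \eqref{sizes} and \eqref{Phis}, we find a non-empty $A''=A_t$ with $|A''|\le\sqrt N$ and $\Phi(A'')\ll LF(N)|A''|$. By \eqref{smallpart}, the set $A=A'A''$ has the required properties.
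\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{fractions}}

Let $a_1<\dots<a_N$, and let $\psi\ge0$ be non-increasing. We first show that
\begin{equation}\label{catlin}
\sum_d\varphi(d)\max_{n\le N,\ d\mid a_n}\frac{\psi(n)}{a_n}\gg\sum_{n\le N}\psi(n)F(n).
\end{equation}
For $j\in\Z$, let $I_j:=\{n\le N:2^j\le\psi(n)/a_n<2^{j+1}\}$. By \eqref{cake}, the left-hand side of \eqref{catlin} is at least $\sum_j2^{j-1}|R(\{a_n:n\in I_j\})|$.

If $m<n$ lie in $I_j$, then $\psi(m)/\psi(n)$ and $a_n/a_m$ are both at least $1$, and their product is less than $2$. So each of them is less than $2$. For non-empty $I_j$, Proposition \ref{many} now gives
\[
2^j\,|R(\{a_n:n\in I_j\})|\gg|I_j|\,F(|I_j|)\max_{n\in I_j}\psi(n)\gg\sum_{n\in I_j}\psi(n)F(n).
\]
Here we used that $F$ is non-increasing and that $\sum_{n\le x}F(n)\ll xF(x)$. Summing over $j$ proves \eqref{catlin}.

\begin{proof}[Proof of Theorem \ref{fractions}]
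The lower bound is \eqref{catlin} with constant $\psi$. The upper bound is Proposition \ref{few}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) We use the divergence part of Catlin's conjecture \cite[Theorem 2]{KM}: if $\chi:\N\to[0,\infty)$ satisfies
\[
\sum_d\varphi(d)\sup_{q:\ d\mid q}\frac{\chi(q)}q=\infty,
\]
then for almost every $\alpha$ there are infinitely many $q$ with $\lVert q\alpha\rVert\le\chi(q)$. Put $\chi(a_n)=\psi(n)$, and $\chi(q)=0$ for all other $q$. Letting $N\to\infty$ in \eqref{catlin} shows that the series diverges. For irrational $\alpha$, every solution $q$ is one of the $a_n$. Hence $W(\psi,\A)$ has full measure.

(ii) For each $k\ge0$, Proposition \ref{few} provides a set $A^{(k)}$ of $2^k$ integers with $\Phi(A^{(k)})\ll2^kF(2^k)$. After dilating these sets, we may assume that $\min A^{(k+1)}>\max A^{(k)}$. Let $\A$ list their union in increasing order, so that $A^{(k)}=\{a_n:2^k\le n<2^{k+1}\}$.

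Suppose that $\lVert a_n\alpha\rVert\le\psi(n)$ for some $n$ in this range. Then $\alpha$ lies within $\psi(2^k)/a_n$ of a reduced fraction whose denominator divides $a_n$. By \eqref{Phi}, the set of such $\alpha\in[0,1)$ has measure at most
\[
2\psi(2^k)\Phi(A^{(k)})\ll2^k\psi(2^k)F(2^k).
\]
Since $\psi F$ is non-increasing and summable, these bounds are summable over $k$. By the first Borel--Cantelli lemma, $W(\psi,\A)$ is a null set.
\end{proof}

\end{document}
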